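\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=30mm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Pl}{\mathcal{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Trace Fields from Truncated Polyhedra:\\
Neumann's Realisation Conjecture for Fields\\ Closed under Complex Conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k\subset\C$ be a non-real number field which is closed under complex conjugation. We show that $k$ is the invariant trace field of a closed hyperbolic 3--manifold. In particular, every number field is contained in such a trace field. The manifold is glued from two handlebodies made of truncated polyhedra, whose shapes are chosen arithmetically so that the angles around every edge sum to exactly $2\pi.$

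\medskip\noindent
\textbf{AMS Classification:} 57K32; 22E40, 11F06\\
\textbf{Keywords:} hyperbolic 3--manifold, invariant trace field, hyperideal polyhedron, handlebody
\end{abstract}


\section{Introduction}

The invariant trace field of a finite volume hyperbolic 3--manifold is a non-real number field $k\subset\C,$ and Neumann \cite{neu} conjectures that every such field occurs, together with every quaternion algebra over it. Arithmetic manifolds realise the fields with exactly one complex place. Cutting and pasting realises certain composita, such as the non-real multiquadratic fields, and further fields are known from particular examples (see Maclachlan and Reid \cite{mr}, and \cite{neu}). The analogous problem for surfaces has been treated by Kahn and Markovic (see \cite{neu}) and by Jeon \cite{jeon}. In dimension three, Mostow rigidity leaves no parameters to adjust. To our knowledge, it has been open even whether every number field is \emph{contained} in an invariant trace field.

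This paper proves the conjecture for fields that are closed under complex conjugation.

\begin{thm}\label{thm:main}
Let $k\subset \C$ be a non-real number field with $\overline{k}=k.$ Then $k$ is the invariant trace field of a closed, orientable hyperbolic 3--manifold. Moreover, if $B$ is a quaternion algebra over $k\cap\R$ and $B\otimes k$ is a division algebra, then the manifold can be chosen with invariant quaternion algebra $B\otimes k.$
\end{thm}

\begin{cor}\label{cor:main}
Every CM field, and every non-real Galois extension of $\Q$ of finite degree, is the invariant trace field of infinitely many pairwise incommensurable closed hyperbolic 3--manifolds. Every number field is contained in the invariant trace field of a closed hyperbolic 3--manifold.
\end{cor}

Theorem~\ref{thm:main} follows from the next result. Note that it places no condition on the Galois conjugates of the field or of the form.

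\begin{thm}\label{thm:form}
Let $F\subset\R$ be a number field and $q$ an anisotropic quadratic form on $F^4$ of signature $(3,1).$ There is a compact, orientable hyperbolic 3--manifold with totally geodesic boundary whose double has holonomy in $SO(q,F)$ and invariant trace field $F(\sqrt{\det q}).$
\end{thm}

Our manifolds are doubles, so the method cannot reach fields with $\overline{k}\neq k.$ That case of the conjecture, and the remaining quaternion algebras, are not settled here.

Our method bears some resemblance to the handlebody construction of Segerman and Tillmann \cite{st}. They observe that drilling the edges out of a triangulation leaves a handlebody, where arbitrary shapes can be developed, and that all obstructions then lie in the holonomies around the edges. They use this to deduce topology from a solution of the gluing equations. We go the other way: we fix shapes over $F,$ assemble them freely into two handlebodies, and arrange that the edges close up when these are glued together.

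Several ideas are borrowed. The shapes come from a cut-and-project set, in the sense of \cite{bhp}. Correcting an approximate solution of matching equations by a homological argument follows the strategy of Kahn and Markovic \cite{km}. The passage from weights to finite graphs is as in Bowen \cite{bow}, and the matching of boundaries in finite covers follows Wise \cite{wise} and Agol \cite{agol}.

\medskip
\textbf{Outline:} Polyhedra with short edges are introduced in Section~\ref{sec:cells}. In Section~\ref{sec:weights}, we put weights on polyhedra defined over $F$ which balance across every face. In Section~\ref{sec:wheels}, these weights are decomposed into cycles of total angle $2\pi$ around the edges. The handlebodies are built, and the main results proved, in Section~\ref{sec:handlebodies}. Section~\ref{sec:examples} gives examples.


\section{Polyhedra with short edges}
\label{sec:cells}

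\subsection{Planes}

Fix $F$ and $q$ as in Theorem~\ref{thm:form}. Let $V=F^4\otimes_F\R,$ with bilinear form $\langle x,x\rangle=q(x).$ Let $\HH^3\subset V$ be the future sheet of $q=-1,$ and $G$ the identity component of $SO(V).$ Give $\Pl=\{a\in V\mid q(a)=1\}$ a $G$--invariant measure. Each $a\in\Pl$ determines a half-space $\langle x,a\rangle\ge 0,$ the plane bounding it, and a closed round disc at infinity. We call the elements of $\Pl$ \emph{planes}, and call two planes \emph{disjoint} if their discs are. In this case
$$t(a,b)=-\langle a,b\rangle=\cosh\ell>1,$$
where $\ell$ is the length of the common perpendicular.

The space of ordered triples of pairwise disjoint planes is $G\times(1,\infty)^3,$ the last factor recording the values of $t.$ So if $a,b$ are disjoint, a plane $x$ disjoint from both is determined by $s(x)=(t(x,a),t(x,b))$ and by the polar angle $\alpha(x)$ of its projection $x^\perp$ to the Euclidean plane $\{a,b\}^\perp.$ With $t=t(a,b),$ $s=s(x)$ and $s'=s(y),$ the orthogonal vectors $a\pm b$ give
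\begin{equation}\label{eq:proj}
\langle x^\perp,y^\perp\rangle=\langle x,y\rangle+\frac{(s_1+s_2)(s_1'+s_2')}{2(t-1)}-\frac{(s_1-s_2)(s_1'-s_2')}{2(t+1)}.
\end{equation}

Let $\eta>0$ be small and $J=[1+\eta,1+2\eta].$ Disjoint planes are \emph{adjacent} if $t(a,b)\in J,$ and \emph{strictly adjacent} if $t(a,b)$ lies in the interior of $J.$ The distance between adjacent planes is comparable to $\sqrt{\eta}.$ A \emph{triangle} is a set of three pairwise adjacent planes.

\subsection{Cells}

We use seven combinatorial types $P$: the tetrahedron, and the bipyramids over a $p$--gon for $p\in\{5,7,11,13,17,19\}.$ Each is the nerve of a standard disc packing. These are four mutually tangent discs, and a ring of $p$ congruent discs between two concentric circles.

\begin{lem}\label{lem:cells}
For small $\eta,$ each assignment of values $t\in J$ to the edges of $P$ is realised by planes close to the standard packing, uniquely up to isometry. They are the vertices of a convex hyperideal polyhedron of type $P.$

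The dihedral angle at an edge of length $\ell$ is $\tau\ell,$ where $\tau$ is a smooth function of the edge parameters on a neighbourhood of $(1,\ldots,1).$ At that point, $\tau=2\cos(\pi/p)$ for an edge ending at an apex of a bipyramid. For the tetrahedron, $\tau=1$ and the derivative of $\tau$ in the parameter of the opposite edge is $1/4.$
\end{lem}

\begin{proof}
For the tetrahedron, the Gram matrix has signature $(3,1).$ For a bipyramid with apexes $a,b,$ equation (\ref{eq:proj}) gives the angle $\theta$ between consecutive equatorial vertices in terms of the edge parameters and $T=t(a,b).$ When all edge parameters are $1,$ it reads $\cos\theta=(3-T)/(1+T).$ So the condition that these angles sum to $2\pi$ determines $T$ smoothly. The standard packing is the vertex set of a convex polyhedron with edges tangent to the sphere at infinity, and convexity persists under perturbation.

If $abx$ and $aby$ are faces, the dihedral angle $\theta$ at $ab$ is the angle between $x^\perp$ and $y^\perp.$ By (\ref{eq:proj}), $\sin^2\theta/(t-1)$ is smooth near the standard packing. It equals $1+t(x,y)$ when $t$ and the entries of $s,s'$ are $1,$ and there $\tau^2=(1+t(x,y))/2.$ For discs of radius $r$ with centres at distance $d,$ this is $(d/2r)^2.$ The stated values follow.
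\end{proof}

Truncating the polyhedron along the planes at its vertices gives a compact polyhedron, termed a \emph{cell} (see \cite{bb}). Its \emph{faces} are the right-angled hexagons corresponding to the triangles of $P.$ They are orthogonal to the truncating planes, and we identify them with the triangles.

The marked cells of type $P$ form the space $\mathrm{Isom}(\HH^3)\times J^{E},$ where $E$ is the set of edges. Give it the product of Haar measure and the uniform probability measure. If $P$ has $v$ vertices, this measure has a density $f_P$ on $\Pl^v.$ The density is positive and continuous on the set of cells, and invariant under isometries and under the symmetries of $P.$ Define $f_\Delta$ for triangles in the same way, using $G\times J^3.$ Integrating $f_P$ over the marked cells that have a given triangle as a specified face, and lie on a given side of it, gives $f_\Delta.$

\subsection{The complex of adjacent planes}

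Let $K$ be the flag complex with vertex set $\Pl\times\N,$ where two vertices are joined if their planes are strictly adjacent. The factor $\N$ only keeps vertices distinct while their planes move. Whenever finitely many vertices are moved, we give them distinct second coordinates; this can be arranged by an automorphism of $K.$ Homology is reduced, with real coefficients.

\begin{lem}\label{lem:acyclic}
$H_i(K)=0$ for $i\le 2.$
\end{lem}

\begin{proof}
Let $L$ be $K$ or the link of a simplex in $K.$ We first note:
\begin{itemize}
\item[$(*)$] If $H_{i-1}$ vanishes for all vertex links of $L,$ then the class of an $i$--cycle in $L$ does not change under small motions of its vertices.
\end{itemize}
Indeed, write the terms of the cycle containing $a$ as $a*z_a,$ and choose a chain $c_a$ in the link of $a$ with boundary $z_a.$ For $a'$ near $a,$ replacing $a$ by $a'$ changes the cycle by $\pm\partial((a-a')*c_a).$ The chains $c_a$ persist under small motions, so the vertices can be moved one after another.

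Every triangle of $K$ has non-empty link by Lemma~\ref{lem:cells}. The planes strictly adjacent to one plane, or to two disjoint planes, form a connected space, and so does $\Pl.$ By $(*)$ with $i=0,$ the links of edges, the links of vertices and $K$ itself are connected.

\emph{The link $L$ of a vertex $a$ has $H_1(L)=0.$} A plane $b$ adjacent to $a$ is determined by its distance $\ell_b$ from $a$ and the foot on $a$ of the common perpendicular. If the feet of $b$ and $c$ are at distance $D,$ then
$$t(b,c)=\sinh\ell_b\sinh\ell_c\cosh D-\cosh\ell_b\cosh\ell_c.$$
So the space of ordered edges of $L$ is included in the space $Y_2$ of pairs with distinct feet by a homotopy equivalence.

For $(b,c)\in Y_2,$ the 1--chains in $L$ with boundary $c-b,$ taken modulo boundaries, form an affine space over $H_1(L).$ Such a chain persists when $b,c$ move slightly, and by $(*)$ the difference of two of them is locally constant. Hence these affine spaces form a covering space of $Y_2.$ Over the edges it has the section given by the edge itself. This extends uniquely to a section $\gamma$ over $Y_2,$ which is antisymmetric by uniqueness. The class $\gamma(b,c)+\gamma(c,d)+\gamma(d,b)$ is locally constant on the connected space of triples with distinct feet. It vanishes at a triangle of $L,$ and hence everywhere. Fixing $d$ with a new foot and summing over the edges of a 1--cycle shows that the cycle bounds.

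\emph{The complex of disjoint discs is acyclic.} For a non-empty open set $U\subset S^2,$ let $K_U$ be defined like $K,$ using all closed round discs in $U$ and joining disjoint ones. We show $H_i(K_U)=0$ for all $U$ by induction on $i.$ If $a'\subset a,$ the link $K_{U\setminus a}$ of $a$ is contained in the link of $a'.$ So, as in $(*),$ replacing $a$ by $a'$ does not change the class of an $i$--cycle. Once its discs are too small to cover $U,$ the cycle can be coned off.

\emph{Conclusion.} A \emph{midpoint} of two disjoint planes is a plane strictly adjacent to both. Let $Y_3$ be the space of triples of pairwise disjoint planes with a midpoint for each pair. It is a bundle with connected fibres over $G\times(1,\infty)^3.$ So the subspace $Y_3^\circ$ where the triple is a triangle of $K$ is included by a homotopy equivalence.

Each point of $Y_3$ gives a hexagonal 1--cycle in $K,$ which over $Y_3^\circ$ bounds four obvious triangles. By $(*)$ with $i=1,$ it bounds everywhere. By $(*)$ with $i=2,$ its fillings modulo boundaries form a covering space of $Y_3.$ The obvious filling therefore extends to an alternating section $\gamma.$ For four pairwise disjoint planes with six midpoints, the alternating sum of the four values of $\gamma$ is a class in $H_2(K).$ It is locally constant on a connected space and vanishes at a 3--simplex of $K,$ so it vanishes.

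Now let $z$ be an $i$--cycle in $K.$ Write $z=\partial c$ in $K_{S^2}$ and choose a midpoint for each edge of $c.$ If $i=1,$ then $z$ is homologous to a sum of hexagons, and so bounds. If $i=2,$ then $[z]=\gamma(z)=\gamma(\partial c)=0.$
\end{proof}

A \emph{configuration} is a finite simplicial complex with a plane at each vertex, such that the ends of each edge are adjacent. A point $o\in\HH^3$ determines a Euclidean norm on $V,$ which we use to measure motions of planes.

\begin{pro}\label{pro:fill}
Given $\eta$ and $R,$ there are $R'$ and $\delta>0$ with the following property. Let $A$ be a configuration with at most $R$ vertices, whose planes pass within $R$ of $o.$ Then $A$ is contained in a configuration $B$ with at most $R'$ vertices, whose planes pass within $R'$ of $o,$ such that $H_i(A)\to H_i(B)$ is zero for $i\le2.$ Moreover, $B$ remains a configuration if its new planes are moved by at most $\delta.$
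\end{pro}

\begin{proof}
Regard the vertices of $A$ as vertices of $K,$ add the edges of $A,$ and take the flag complex. Let $e$ be an added edge. Each vertex of its link is strictly adjacent to some midpoint of $e,$ and the midpoints span a connected graph by $(*).$ So $e$ can be removed from any cycle of dimension at most two by adding a boundary, and this introduces only edges of $K.$ By Lemma~\ref{lem:acyclic}, there is then a finite $B\supset A$ killing $H_i(A)$ for $i\le 2,$ all of whose new edges are strict. The same $B$ works for all configurations near $A,$ and after small motions of its new planes. The set of all $A$ is compact.
\end{proof}


\section{Weights on arithmetic cells}
\label{sec:weights}

\subsection{Pools}

Let $V'=\bigoplus F_v^4$ and $H=\prod SO(q,F_v),$ where $v$ runs over the archimedean places of $F$ other than the given one. The symmetric space $X$ of $H$ is non-positively curved, and may be a point. We view it as an $H$--orbit of Euclidean norms $\|\cdot\|_\omega$ on $V',$ in such a way that $\omega\mapsto\|x\|^2_\omega$ is convex along geodesics. All these norms have unit balls of the same volume.

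Let $\OO$ be the ring of integers of $F.$ Since $q$ is anisotropic, $SO(q,\OO)$ acts properly and cocompactly on $\HH^3\times X$ \cite{bhc}. By residual finiteness, it has a torsion-free subgroup $\Lambda\subset G$ of finite index whose non-trivial elements move every point by at least $1.$

For $h\in\N,$ $\omega\in X$ and $0<s\le1,$ let
$$\Pi_\omega(s)=\{x\in h^{-1}\OO^4\mid 1\le q(x)\le 2,\ \|x\|_\omega\le s\}.$$
The \emph{pool} at $\omega$ is $\Pi_\omega=\Pi_\omega(1).$ Note that $\Pi_\omega=-\Pi_\omega$ and $\lambda\Pi_\omega=\Pi_{\lambda\omega}$ for $\lambda\in\Lambda.$ Each $x$ in the pool is viewed as the plane $x/\sqrt{q(x)},$ but different vectors count as different vertices.

From now on, $O(\cdot)$ and $o(\cdot)$ refer to $h\to\infty$ with $\eta$ fixed, unless stated otherwise. They are uniform in all other data.

\begin{lem}\label{lem:equi}
Let $n$ be a suitable constant times $h^{4[F:\Q]}.$ For fixed $s,$ the counting measure of $g\Pi_\omega(s),$ divided by $n,$ converges vaguely to $s^{\dim V'}$ times the measure on $\Pl,$ uniformly in $g\in G$ and $\omega\in X.$
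\end{lem}

\begin{proof}
By cocompactness, we may assume that $(g,\omega)$ lies in a compact set. The claim is then the convergence of Riemann sums for the lattice $h^{-1}\OO^4$ in $V\oplus V'.$
\end{proof}

We apply this to compact families of bounded, compactly supported functions, such as the $f_P$ with some vertices fixed. Their discontinuities lie on the null sets where an edge parameter is in $\partial J,$ so their normalised sums over the pool converge uniformly to their integrals.

\subsection{Balancing the faces}

Give a cell $S$ of type $P,$ with $v$ vertices in the pool, the weight $w^0(S)=f_P(S)/n^v.$ The cells of type $P$ on either side of a triangle in the pool then have total weight $(c_P+o(1))f_\Delta/n^3.$ Here $c_P>0$ depends only on $P,$ and equals $1$ for the tetrahedron. A system of weights is \emph{balanced} if the totals on the two sides of every triangle are exactly equal.

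\begin{pro}\label{pro:balance}
Consider either the tetrahedra alone, or the cells of all seven types. For large $h,$ there are balanced weights on these cells in $\Pi_\omega$ which equal $(1+o(1))w^0$ and depend on $\omega$ in a Borel, $\Lambda$--equivariant way.
\end{pro}

\begin{proof}
Write $\Pi=\Pi_\omega,$ and let $K_\Pi$ be the flag complex of adjacency on $\Pi.$ Orient the cells by $\HH^3.$ Then $\partial w^0$ is a locally finite 2--cycle in $K_\Pi$ with coefficients $o(n^{-3}).$ The weights $w^0$ of the tetrahedra are bounded below by a constant times $n^{-4}.$ So it suffices to find a 3--chain $c$ in $K_\Pi$ with $\partial c=\partial w^0$ and coefficients $o(n^{-4}).$

\emph{Step 1: A coarse complex.} Fix a torsion-free cocompact lattice $\Gamma_0<G,$ a locally finite $\Gamma_0$--invariant cover of $\HH^3$ by balls, and a smooth invariant partition of unity $\{\varphi_i\}$ subordinate to it. A simplex $\sigma=[i_0,\ldots,i_r]$ of the nerve has the Whitney form \cite{whi}
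$$\varphi_\sigma=r!\sum_j(-1)^j\varphi_{i_j}\,d\varphi_{i_0}\cdots\widehat{d\varphi_{i_j}}\cdots d\varphi_{i_r}.$$
The map $I(C)=\sum_\sigma(\int_C\varphi_\sigma)\sigma$ is an augmentation preserving chain map from polyhedral chains in $\HH^3$ to chains in the nerve. Let $E$ be obtained from the nerve by adding a vertex for each $a\in\Pi,$ and the cone $a*\sigma$ whenever the balls of $\sigma$ have a common point on the plane $a.$

Let $S$ be an edge or triangle of $K_\Pi,$ or a cell. Denote by $|S|$ the corresponding perpendicular, hexagon or truncated polyhedron, and by $S_a$ the part of $\partial|S|$ on the plane $a.$ Then
$$\pi(a)=a,\qquad \pi(S)=I(|S|)-\sum_a a*I(S_a)$$
defines a chain map to $E.$

By invariance, the truncated cells cover $\HH^3$ with constant density $\lambda_1$ with respect to the measures $f_P.$ Likewise, the polygons $S_a$ of the cells with a given vertex $a$ cover that plane with constant density $\lambda_2.$ Put
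$$Z=\lambda_1I(\HH^3)-\frac{\lambda_2}{n}\sum_{a\in\Pi}a*I([a]),$$
where $[a]$ is the plane oriented as the boundary of the complement of its half-space. Since $[-a]=-[a]$ and $\Pi=-\Pi,$ the chain $Z$ is a cycle. By Lemma~\ref{lem:equi}, $\pi(w^0)-Z$ has coefficients $o(1)$ on the simplices $\sigma$ and $o(n^{-1})$ on the cones $a*\sigma.$

\emph{Step 2: Returning to the pool.} We construct a random chain map $\rho$ from the 3--skeleton of $E$ to $K_\Pi,$ with $\rho(a)=a.$ We also construct a random chain homotopy $D$ on the 2--skeleton of $K_\Pi,$ with $D(a)=0$ and $\partial D+D\partial=\rho\pi-\mathrm{id}.$ Both are first defined in abstract configurations with planes in $\Pi,$ and then mapped to $K_\Pi.$

Treat the simplices $\sigma$ of $E$ in order of dimension, and then the edges and triangles of $K_\Pi.$ Each time, we must fill a cycle, namely $\rho(\partial\sigma)$ or $\rho\pi(\sigma)-\sigma-D(\partial\sigma).$ It lies in a configuration $A(\sigma),$ made of boundedly many earlier configurations and the face of $\sigma$ spanned by its pool vertices. Apply Proposition~\ref{pro:fill}, with $o$ the centre of $\sigma$ (or of its face in the nerve), to obtain $B(\sigma).$ Move each new plane of $B(\sigma)$ independently to a uniformly chosen element of $\Pi$ within $\delta$ of it. By Lemma~\ref{lem:equi}, the number of choices is at least a constant times $n.$ Then fill the cycle in $B(\sigma).$ By induction, these configurations have bounded size, so the filling can be chosen with bounded coefficients.

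Now let $c$ be the expectation of $\rho(\pi(w^0)-Z)-D(\partial w^0).$ Then
$$\partial c=\rho\pi(\partial w^0)-\partial D(\partial w^0)=\partial w^0.$$

\emph{Step 3: The size of $c.$} Fix a tetrahedron $T$ of $K_\Pi.$ Consider a simplex $\sigma$ with $r$ pool vertices, so that $r\le 1$ in the first term of $c$ and $r=3$ in the second. Its coefficient is $o(n^{-r}).$ It can only contribute to $T$ if it lies within a bounded distance of $T,$ because the points near two adjacent planes form a bounded set.

Suppose exactly $j$ pool vertices of $\sigma$ belong to $T.$ There are $O(n^{r-j})$ such simplices near $T.$ For $\sigma$ to contribute, the other $4-j$ vertices of $T$ must be hit by randomly placed vertices of $B(\sigma).$ These come from a bounded list, and each takes a given value with probability $O(1/n),$ conditionally on the earlier choices. So the coefficient of $T$ in $c$ is
$$\sum_{r,j} o(n^{-r})\,O(n^{r-j})\,O(n^{j-4})=o(n^{-4}).$$

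Finally, $\Gamma_0$ acts freely on the centres, so all choices can be made in a Borel and $\Gamma_0$--equivariant way. The construction applies to each $g\Pi.$ Averaging $g^{-1}c(g\Pi)$ over $\Gamma_0\backslash G$ makes it $G$--equivariant, and hence $\Lambda$--equivariant.
\end{proof}

Let $u_\omega$ be the balanced weights on tetrahedra alone. Their total on either side of a triangle $\Delta$ is
$$m_\omega(\Delta)=(1+o(1))f_\Delta/n^3.$$
Let $w_\omega$ be the balanced weights on all types, scaled by a fixed constant so that their total on either side is $(\frac12+o(1))m_\omega(\Delta).$ We add to this second system one \emph{flat cell} for each $\Delta.$ Its two faces are the two sides of $\Delta,$ its angles are zero, and it counts as lying on both sides. Its weight is chosen to bring the total up to exactly $m_\omega(\Delta).$

\subsection{Anchors}

We now replace the continuous parameter $\omega$ by finitely many labels. The stabiliser in $\Lambda$ of an adjacent pair $e=\{a,b\}$ fixes a point of $\HH^3,$ so its non-trivial elements move each point of $X$ by at least $1.$ We can therefore choose $1$--separated, $1$--dense sets $N_e\subset X$ with $N_{\lambda e}=\lambda N_e.$ The elements of $N_e$ are the \emph{anchors} of $e.$ Let $\psi_e(\cdot\mid\omega)$ be the uniform distribution on the anchors within distance $100$ of $\omega.$ Its non-zero values are bounded below by a constant depending only on $X.$

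An \emph{anchored} edge, triangle or cell has an anchor $z_e$ chosen for each of its edges. For an anchored cell, put
$$w(S)=\int_X w_\omega(S)\prod_{e\subset S}\psi_e(z_e\mid\omega)\,d\omega,$$
where $w_\omega(S)=0$ unless the vertices of $S$ lie in $\Pi_\omega.$ Define $u(T)$ and $m(\Delta)$ in the same way, and discard all objects of weight zero. The weights are $\Lambda$--invariant. The group $\Lambda$ acts freely on anchored edges, triangles and cells, and by cocompactness it has finitely many orbits on them. For each anchored triangle $\Delta$ and each of its sides,
\begin{equation}\label{eq:balance}
\sum_T u(T)=\sum_S w(S)=m(\Delta),
\end{equation}
where the sums are over the anchored cells on that side with face $\Delta.$


\section{Closing up around the edges}
\label{sec:wheels}

\subsection{Steps and wheels}

Fix an anchored edge $e=\{a,b\}$ of length $\ell,$ and a direction of rotation about it. A \emph{$u$--move} starts at an anchored triangle $\Delta$ containing $e.$ It chooses a tetrahedron $T$ on the forward side with probability $u(T)/m(\Delta),$ and passes to the other face of $T$ containing $e.$ A \emph{$w$--move} is defined likewise. A \emph{step} is a $w$--move followed by four $u$--moves.

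The \emph{weight} of a sequence of moves is $m(\Delta)$ times its probability, where $\Delta$ is the initial triangle. This is the product of the weights of its cells divided by the product of $m$ over the intermediate triangles. By (\ref{eq:balance}), the measure $m$ is stationary.

\begin{defn}
A \emph{wheel} about $e$ is a cyclic sequence of consecutive steps whose dihedral angles sum to $2\pi.$
\end{defn}

\begin{pro}\label{pro:wheels}
For all small $\eta$ and then all large $h,$ the following holds after replacing $u,w,m$ by nearby invariant, positive rational solutions of (\ref{eq:balance}). There are invariant, non-negative rational weights on the wheels such that the weight of each pair of consecutive steps is the total weight of the wheels containing it.
\end{pro}

This is proved by showing that the walk forgets its starting point within a fraction of a turn. In this section, $c$ denotes positive constants depending only on $F$ and $q,$ and angles about $e$ are lifted to $\R.$

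\subsection{The model walk}

The \emph{model walk} on the planes adjacent to $a$ and $b$ uses the densities $f_P$ in place of the weights. In each move, the type of the cell and the position of the edge in it have a fixed law, and the new edge parameters are independent and uniform in $J.$ Let $r(x)$ be the density, with respect to the measure on $\Pl,$ of the probability measure for which $\alpha(x)$ mod $2\pi$ and $s(x)$ are uniform. Let $g(x,x')$ be the sum over $j$ of the density at $x'$ of the position after $j$ steps from $x.$

\begin{lem}\label{lem:model}
There is $c>0$ such that for each $\alpha_0\in(0,\pi)$ and all sufficiently small $\eta,$
$$g(x,x')\ge c\,r(x')/\ell\qquad\text{whenever }\ \alpha_0/2\le\alpha(x')-\alpha(x)\le 2\alpha_0.$$
\end{lem}

\begin{proof}
Here $O(\cdot)$ and $o(\cdot)$ refer to $\eta\to0.$ The values of $s$ at the ends of the steps are independent and uniform, and we condition on them. The angles of the steps, divided by $\ell,$ are then independent. By Lemma~\ref{lem:cells}, each has the form $4+\tau_0+O(\eta).$ Here $\tau_0$ has a fixed law on a finite set, and takes each of the values $0,$ $1$ and $\beta_p=2\cos(\pi/p)$ with positive probability.

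Let $\phi(\xi)$ be the expectation of $\exp(2\pi i\xi\,\cdot\,)$ for one of these variables. Write $\|\cdot\|$ for the distance to the nearest integer, and $d(\xi)=\max(\|\xi\|,\max_p\|\xi\beta_p\|).$ The six numbers $\beta_p$ are irrational and lie in linearly disjoint fields, so together with $1$ they are independent over $\Q.$ Schmidt's theorem \cite{sch} then gives $\max_p\|j\beta_p\|\ge c_\epsilon j^{-1/6-\epsilon}$ for all positive integers $j.$ Hence $d(\xi)\ge c|\xi|^{-1/5}$ for $|\xi|\ge1/2.$ We bound $\phi$ in three ranges.
\begin{enumerate}
\item For $|\xi|\le1/2,$ the values $0$ and $1$ give $|\phi|\le1-c\xi^2.$
\item For $1/2\le|\xi|\le\eta^{-4/5},$ we have $d(\xi)\ge c\eta^{4/25},$ whereas the errors in the phases are $O(\eta^{1/5}).$ So $|\phi|\le1-c\eta^{8/25}.$
\item For $|\xi|\ge\eta^{-4/5},$ condition on everything except the parameter opposite $e$ in the last tetrahedron. It is uniform on an interval of length $\eta,$ and the variable depends on it smoothly with derivative near $1/4.$ So $|\phi|\le1-c\eta^{2/5}$ and $|\phi|=O(1/|\eta\xi|).$
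\end{enumerate}
Let $\mu$ be the mean of $4+\tau_0,$ and $N=(\alpha(x')-\alpha(x))/(\ell\mu).$ This is comparable to $\eta^{-1/2}.$ For $|j-N|\le\sqrt N,$ the integral of the product of $j$ such functions over the last two ranges is smaller than every power of $\eta.$ Also, the errors $O(\eta)$ add up to $o(1).$ Fourier inversion now gives the local limit theorem: the density of the sum of $j$ steps is the Gaussian density, with the mean and variance of $j$ copies of $4+\tau_0,$ up to $o(N^{-1/2}).$ At $N\mu$ it is thus at least $c/\sqrt N.$ Sum over $j$ and rescale by $\ell.$
\end{proof}

\subsection{The arithmetic walk}

Let $M_e$ be the sum of $m(\Delta)$ over the anchored triangles containing $e.$ Let $\mathcal{G}(\Delta,\Delta')$ be the probability that some step of the walk from $\Delta$ ends at $\Delta'.$

\begin{lem}\label{lem:walk}
There is $c>0$ such that for $\alpha_0$ and $\eta$ as in Lemma~\ref{lem:model} and all large $h,$
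$$\mathcal{G}(\Delta,\Delta')\ge c\,m(\Delta')/(\ell M_e)$$
whenever the angle from $\Delta$ to $\Delta'$ lies in $[\alpha_0/2,2\alpha_0].$
\end{lem}

\begin{proof}
Let $C$ be the convex set of all $\omega$ within $100$ of $z_e$ for which $a,b\in\Pi_\omega.$ Let $\nu$ be the probability measure on $C$ with density proportional to $\psi_e(z_e\mid\omega).$ It is comparable to normalised volume.

Say that two points of $C$ are \emph{close} if their distance is at most $150.$ Any two points of $C$ are both close to all points of a set of $\nu$--measure at least $c.$ Indeed, contract $C$ by the factor $1/4$ towards their midpoint; this map has Jacobian at least $c.$

For an anchored triangle $\Delta$ with third vertex $x,$ put
$$\chi_\Delta(\omega)=\mathbf{1}[x\in\Pi_\omega]\;\psi_{ax}(z_{ax}\mid\omega)\,\psi_{bx}(z_{bx}\mid\omega)\le 1.$$
By Lemma~\ref{lem:equi},
\begin{equation}\label{eq:stationary}
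\frac{m(\Delta)}{M_e}=(1+o(1))\frac{r(x)}{n}\int\chi_\Delta\,d\nu.
\end{equation}
A move from $\Delta$ can be performed as follows. Choose $\omega$ with law $(1+o(1))\chi_\Delta\nu/\!\int\chi_\Delta d\nu,$ choose a cell using the weights at $\omega,$ and choose the new anchors using $\psi(\cdot\mid\omega).$ Whichever $\omega$ is chosen, the law of the new vertex converges weakly to that of the model move, uniformly in $x.$ The model moves are weakly continuous in $x,$ so the same holds for any bounded number of moves. More precisely, given $\omega,$ a $u$--move reaches $\Delta_1,$ with third vertex $y,$ with probability
$$(1+o(1))\,\kappa(x,y)\,\chi_{\Delta_1}(\omega)/n,$$
where $\kappa$ is the density of the model $u$--move.

There is a constant $s_0$ such that $\Pi^*=\Pi_{z_e}(s_0)$ is contained in $\Pi_\omega$ for all $\omega\in C.$ If $\omega,\omega'$ are close, then every edge has an anchor within $100$ of both. So for $y\in\Pi^*,$ the sum of $\chi_{\Delta_1}(\omega)\chi_{\Delta_1}(\omega')$ over the anchorings $\Delta_1$ of $aby$ is at least $c.$

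Now consider four $u$--moves from a triangle with third vertex $y_0$ to $\Delta',$ with third vertex $x'.$ Keep only those paths whose three intermediate vertices lie in $\Pi^*$ and whose successive parameters $\omega$ are close. By the above, the probability of reaching $\Delta'$ is at least
$$\frac{c}{n^4}\sum_{y_1,y_2,y_3\in\Pi^*}\kappa(y_0,y_1)\cdots\kappa(y_3,x')\int\chi_{\Delta'}\,d\nu
\ \ge\ \frac{c}{n}\bigl(\kappa^{(4)}(y_0,x')-o(1)\bigr)\int\chi_{\Delta'}\,d\nu.$$
The density $\kappa^{(4)}$ of four model moves is continuous. Average over the position $y_0$ after the $w$--move of the $j$th step, and sum over the boundedly many relevant $j.$ This gives
$$\mathcal{G}(\Delta,\Delta')\ge\frac cn\bigl(g(x,x')-o(1)\bigr)\int\chi_{\Delta'}\,d\nu.$$
Now apply Lemma~\ref{lem:model} and (\ref{eq:stationary}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:wheels}]
A step \emph{crosses} the angle $\beta$ if it starts at or before $\beta$ and ends after it. By stationarity, the total weight $\Phi$ of the steps crossing $\beta$ is independent of $\beta.$ Each step advances by at least $\ell,$ so $2\pi\Phi\ge\ell M_e.$

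Let $\nu_\beta$ be the weight divided by $\Phi,$ viewed as a probability measure on the steps crossing $\beta.$ For $\beta<\beta',$ the walk gives a transition matrix from the steps crossing $\beta$ to those crossing $\beta',$ and it takes $\nu_\beta$ to $\nu_{\beta'}.$ Its density with respect to $\nu_{\beta'}$ is $\Phi\,\mathcal{G}(\Delta,\Delta')/m(\Delta'),$ where $\Delta$ is the end of the first step and $\Delta'$ the start of the second. For $\beta'-\beta=\alpha_0,$ this is at least a constant $c<1$ by Lemma~\ref{lem:walk}.

Choose $j$ with $(1-c)^j<1/3.$ Since $c$ does not depend on $\alpha_0,$ we may take $\alpha_0=2\pi/(3j),$ and then choose $\eta$ and $h.$ Composing $j$ transitions gives density at least $1-(1-c)^j>2/3$ across a third of a turn. Fix three equally spaced angles, with measures $\nu_1,\nu_2,\nu_3$ and cyclic transition densities $p_1,p_2,p_3.$ There are finitely many orbits of anchored edges, so the inequalities $p_i>2/3$ survive when the weights are replaced by nearby rational solutions of (\ref{eq:balance}).

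Give a triple $(x,y,z)$ of crossing steps the positive weight
$$\Phi\,\nu_1(x)\nu_2(y)\nu_3(z)\,\bigl(p_1(x,y)+p_2(y,z)+p_3(z,x)-2\bigr).$$
Summing over $z$ gives $\Phi\,\nu_1(x)\nu_2(y)p_1(x,y),$ which is the weight of all paths from $x$ to $y,$ and similarly for the other two pairs. Join $x$ to $y,$ $y$ to $z$ and $z$ to $x$ by independent walks conditioned on their end steps. The result is a wheel. Each pair of consecutive steps lies in exactly one of the three paths, and so receives its correct weight. Do this for one anchored edge in each orbit, and translate by $\Lambda.$
\end{proof}


\section{The two handlebodies}
\label{sec:handlebodies}

We fix the rational weights of Proposition~\ref{pro:wheels}. All cells and triangles are now anchored, and are considered up to the action of $\Lambda.$

\subsection{Finite graphs with given statistics}

Suppose we are given finitely many kinds of vertices, each with a list of half-edges and a positive rational weight. Suppose also that the kinds of half-edges are paired, and that paired kinds have equal total weight. These data define a random tree. The root is chosen in proportion to its weight. At each free half-edge, a vertex with a matching half-edge is attached independently, again in proportion to its weight.

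\begin{lem}\label{lem:graph}
For each $r\ge0,$ there is a finite graph made of such vertices, possibly disconnected, in which the ball of radius $r$ about a lift of a uniformly chosen vertex to the universal cover has the same law as in the random tree.
\end{lem}

\begin{proof}
For $r=0,$ take a suitable even multiple of the weights and pair off the half-edges. In general, apply this with the balls of radius $r$ as the kinds of vertices. The kind of a half-edge is now the union of the balls of radius $r-1$ about its two ends. The totals match, because the weight of a finite subtree is the product of its vertex weights divided by the product of its edge totals, whichever vertex is the root. By induction on the radius, the kind of each vertex is its actual ball.
\end{proof}

\subsection{Strips and sheets}

An ordered tetrahedron $(v_0,v_1,v_2,v_3)$ has \emph{base} $v_1v_2v_3$ and \emph{sides} $v_0v_iv_{i+1},$ where $i\in\{1,2,3\}$ is read modulo $3.$ Two ordered tetrahedra are \emph{$i$--neighbours} if they lie on opposite sides of a common face with
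$$(v_0,v_i,v_{i+1})=(v'_{i+1},v'_i,v'_0).$$
By (\ref{eq:balance}), the weights $u$ define a random labelling by ordered tetrahedra of the trivalent tree $\mathbb{T}$ with edges coloured $1,2,3.$ We call its law the \emph{Markov law}.

The base edge $v_iv_{i+1}$ becomes $v_0v_i$ in the $i$--neighbour. It is again $v_0v_i$ in the $(i-1)$--neighbour of that, and it is a base edge in the $i$--neighbour of the latter. So every edge is surrounded by exactly four tetrahedra, running from one base to another. We call such a path, with colours $i,i-1,i,$ a \emph{strip}. Four consecutive tetrahedra about an edge can be ordered as a strip in six ways, corresponding to the orderings of either end triangle.

A \emph{sheet} is a maximal subtree of $\mathbb{T}$ obtained by joining strips at their ends. The ends are its \emph{branch nodes}, and have valence three in the sheet. Each node of $\mathbb{T}$ is a branch node of one sheet. It lies on three further sheets, one for each pair of edges at that node. Each edge of $\mathbb{T}$ lies on three sheets.

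\begin{lem}\label{lem:overlap}
The intersection of two distinct sheets has diameter at most three.
\end{lem}

\begin{proof}
At each interior node of a common path, one of the two sheets must have a branch node. But each sheet branches at only one of any three consecutive nodes. So there are at most two interior nodes.
\end{proof}

\subsection{The first handlebody}

The first handlebody consists of cells from the system $w,$ joined along their edges by wheels.

A \emph{capped cell} is a cell $S$ with an ordered tetrahedron $T_j,$ termed a \emph{cap}, based on the outside of each face $\Delta_j.$ Its weight is $w(S)\prod_j u(T_j)/(6m(\Delta_j)).$ In each wheel, order each run of four tetrahedra as a strip, dividing the weight equally among the choices. A \emph{corner} is a cell with one of its edges and the two caps at that edge. By Proposition~\ref{pro:wheels}, each corner has the same total weight in the capped cells as in the wheels. So we obtain a random bipartite tree, whose vertices are capped cells and wheels and whose edges are corners.

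Each cap in this tree is the end of three strips, one in each of the wheels at its base edges. Following these strips gives a sheet labelled by ordered tetrahedra, and this labelling has the Markov law. Indeed, by (\ref{eq:balance}) the caps occur in proportion to $u.$ Given a capped cell, the wheels at its edges are independent. By Proposition~\ref{pro:wheels}, the strip leaving a corner in either direction has the Markov law, conditioned on its first tetrahedron. Finally, the exploration of a sheet never returns to a wheel or a cell.

Let $Y$ be a finite graph given by Lemma~\ref{lem:graph}, with $r$ large. Its caps and strips form a finite coloured graph $\Sigma,$ the \emph{boundary} of $Y.$ Send each cap to its cell, and each strip to the path of length two through its wheel. This is an immersion, so each component of $\Sigma$ is $\pi_1$--injective in $Y.$

A \emph{chart} of a sheet is a colour preserving covering map onto a component of $\Sigma$ which takes branch nodes to caps. It is determined by the image of any one branch node, and this image can be any cap. A chart labels the sheet by ordered tetrahedra. By the choice of $Y,$ the labels given by a uniformly chosen chart have the Markov law on every subtree of diameter at most seven.

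\subsection{The second handlebody}

The second handlebody consists of tetrahedra glued along their sides. As in \cite{st}, it has no interior edges, so nothing has to close up.

Let $Q$ be a finite graph covered by $\mathbb{T}.$ Its \emph{boundary} $\partial Q$ is the disjoint union of the quotients of the sheets by their stabilisers, one for each orbit. These are finite graphs immersed in $Q.$

\begin{lem}\label{lem:Q}
There is a finite disjoint union $Q$ of such graphs, labelled by ordered tetrahedra so that the ends of each edge of colour $i$ are $i$--neighbours, with a label preserving covering $\partial Q\to\Sigma$ of constant degree.
\end{lem}

\begin{proof}
Consider a family of sheets through a common node. Let $U$ be a subtree of diameter at most seven which contains that node and all their pairwise intersections. Label $U$ by the Markov law. Then choose for each sheet, independently, a uniform chart among those agreeing with the labels on its intersection with $U.$

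The resulting law on tuples of charts does not change if $U$ is enlarged to another such subtree $U'.$ Indeed, different sheets enter different components of $\mathbb{T}\setminus U.$ So, given the labels on $U,$ their labels in $U'\setminus U$ are independent, and each has the law induced by its own random chart.

By Lemma~\ref{lem:overlap}, we may take the ball of radius three for the four sheets through a node. This gives rational weights on quadruples of charts, which will be our kinds of vertices. They are invariant under the colour preserving automorphisms of $\mathbb{T}.$ The kind of a half-edge is the triple of charts of the sheets through that edge. Taking for $U'$ the union of the balls about its two ends shows that this triple has the same law from either end.

Lemma~\ref{lem:graph} with $r=0$ now gives $Q.$ The four charts at a node give it the same label, and the charts continue along the sheets to define $\partial Q\to\Sigma.$ The chart of the sheet branching at a random node is uniform, so every cap has the same number of preimages.
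\end{proof}

\subsection{Gluing the handlebodies}

We use the following consequence of Wise's malnormal special quotient theorem \cite{wise, agm} and the Dehn filling theorem \cite{osin}.

\begin{thm}[Wise]\label{thm:wise}
Let $P_1,\ldots,P_r$ be a malnormal family of finitely generated subgroups of a finitely generated free group $\Gamma.$ There are finite index subgroups $\dot P_i\le P_i$ with the following property. For any finite index normal subgroups $N_i\lhd P_i$ with $N_i\le\dot P_i,$ there is a finite index normal subgroup $\Gamma'\lhd\Gamma$ with $\Gamma'\cap P_i=N_i$ for all $i.$
\end{thm}

Indeed, the cited results say that the quotient of $\Gamma$ by the $N_i$ is virtually special, hence residually finite, and that each finite group $P_i/N_i$ injects into it.

\begin{pro}\label{pro:glue}
There is a compact, orientable hyperbolic 3--manifold $M$ with totally geodesic boundary, glued from cells by elements of $\Lambda,$ in which every cell of positive weight $w$ occurs.
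\end{pro}

\begin{proof}
By Lemma~\ref{lem:overlap}, two distinct sheets do not share an axis. So the boundary subgroups of each component of $Q$ form a malnormal family, and Theorem~\ref{thm:wise} gives subgroups $\dot P_i.$ Each has finite index in the fundamental group of some component $\Sigma_j$ of $\Sigma.$

By Hall's theorem \cite{hall}, finitely generated subgroups of free groups are separable. So each component of $Y$ has a finite regular cover which induces, on each of its $\Sigma_j,$ a normal subgroup $N_j\lhd\pi_1\Sigma_j$ contained in all the relevant $\dot P_i.$ Let $\widehat\Sigma_j$ be the corresponding cover of $\Sigma_j.$ By Theorem~\ref{thm:wise}, each component of $Q$ has a finite cover whose boundary consists of copies of the $\widehat\Sigma_j.$

Since $\partial Q\to\Sigma$ has constant degree, we can take disjoint copies of these covers to obtain covers $Y'$ and $Q'$ whose boundaries have the same degree over every $\Sigma_j.$ They then contain the same number of copies of each $\widehat\Sigma_j.$ Identify the two boundaries over $\Sigma.$

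Now glue the tetrahedra of $Q'$ along their sides. Glue each base to the face of the cell of $Y'$ carrying the corresponding cap. The caps and the strips of $Y'$ only record this gluing, and flat cells simply join two bases. Each face pairing is given by a unique element of $\Lambda,$ and the cells lie on opposite sides of the face.

Every edge of a tetrahedron lies on a strip, and every strip and every edge of a cell of $Y'$ belongs to a wheel. So the cycle of cells around any edge is a wheel. It has trivial holonomy and total angle $2\pi.$ The truncating planes are orthogonal to the faces, so the truncation polygons fit together to form a totally geodesic boundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:form}]
We first check that for large $h,$ there is an edge $\{a,b\}$ of positive weight for which
$$t(a,b)^2=\frac{\langle a,b\rangle^2}{q(a)q(b)}$$
generates $F.$ If this number lies in a proper subfield, it equals its image under one of the other embeddings of $F.$ This confines $(a,b)$ to a nowhere dense subset of $(V\oplus V')^2.$ The strictly adjacent pairs with $1<q<2$ and $\|\cdot\|_\omega<1$ form a non-empty open set. For large $h,$ it therefore contains a pair from $h^{-1}\OO^4$ as required. This pair lies in $\Pi_{\omega'}$ for all $\omega'$ near $\omega,$ so it has positive weight.

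Let $M$ be a component of the manifold in Proposition~\ref{pro:glue} containing this edge. Its holonomy lies in $\Lambda,$ and its boundary planes develop to planes defined by vectors in $F^4.$ The reflections in these planes lie in $O(q,F).$ So the double of $M$ is a closed hyperbolic manifold whose group $\Gamma$ lies in $SO(q,F).$

The invariant trace field $k\Gamma$ is generated by the numbers $\tr^2\gamma$ for $\gamma\in\Gamma<PSL_2(\C)$ \cite{mr}. Let $k=F(\sqrt{\det q}).$ Over $k,$ the Hodge operator splits $\bigwedge^2F^4$ into the adjoint representation of $PSL_2(\C)$ and its complex conjugate. Since $\gamma$ has adjoint trace $\tr^2\gamma-1,$ we have $k\Gamma\subseteq k.$ The product of the reflections in $a$ and $b$ lies in $\Gamma$ and has $\tr^2=4t(a,b)^2,$ so $F\subseteq k\Gamma.$ The invariant trace field of a lattice is not real, and $[k:F]=2.$ Hence $k\Gamma=k.$
\end{proof}

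\begin{proof}[Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Let $F=k\cap\R,$ so that $k=F(\sqrt d)$ for some negative $d\in F.$ Let $B=(\alpha,\beta)_F$ be such that $B\otimes k$ is a division algebra. Put
$$q=\pm\langle-\alpha,-\beta,\alpha\beta,d\rangle,$$
with the sign chosen to give signature $(3,1).$ Over $k,$ this is a multiple of the norm form of $B\otimes k,$ so it is anisotropic. Theorem~\ref{thm:form} gives a closed manifold with invariant trace field $k.$

The squares in its group have trivial spinor norm, so they lift to the even Clifford algebra of $q,$ which is $B\otimes k.$ They span the invariant quaternion algebra over $k,$ which is therefore $B\otimes k.$

We can take for $B$ the algebra ramified at exactly two finite primes of $F$ that split in $k.$ This gives infinitely many non-isomorphic division algebras $B\otimes k,$ and hence infinitely many commensurability classes. CM fields and Galois extensions of $\Q$ are closed under complex conjugation. Finally, any number field lies in the Galois closure of its compositum with $\Q(i).$
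\end{proof}


\section{Some specimens}
\label{sec:examples}

\subsection{Abelian fields}

By Corollary~\ref{cor:main}, every non-real abelian number field is the invariant trace field of a closed hyperbolic 3--manifold. This includes all cyclotomic fields $\Q(e^{2\pi i/j})$ with $j\ge3.$

\subsection{A form with indefinite conjugates}

The polynomial $x^5-x-2$ is irreducible modulo $5$ and has exactly one real root $\alpha.$ It has a simple root modulo $2,$ so $F=\Q(\alpha)$ embeds in $\Q_2.$ The form $q=\langle1,1,1,-7\rangle$ is anisotropic over $\Q_2,$ and hence over $F.$ Theorem~\ref{thm:form} gives a cocompact lattice in $SO(q,F)$ with invariant trace field $\Q(\alpha,\sqrt{-7}).$ Here $F$ has two complex places, so $SO(q,\OO)$ is not discrete in the isometry group of $\HH^3.$

\subsection{A field out of reach}

The field generated by a root of $x^4-x+1$ is totally imaginary and has no quadratic subfield, so it is not closed under complex conjugation. A manifold with this invariant trace field has no orientation reversing isometry. The construction above does not apply to it.


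\begin{thebibliography}{99}

\bibitem{agol} Ian Agol: \emph{The virtual Haken conjecture}, with an appendix by Agol, Groves and Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem{agm} Ian Agol, Daniel Groves, Jason F. Manning: \emph{An alternate proof of Wise's malnormal special quotient theorem}, Forum Math. Pi 4 (2016), e1.

\bibitem{bb} Xiliang Bao, Francis Bonahon: \emph{Hyperideal polyhedra in hyperbolic 3-space}, Bull. Soc. Math. France 130 (2002), 457--491.

\bibitem{bhp} Michael Bj\"orklund, Tobias Hartnick, Felix Pogorzelski: \emph{Aperiodic order and spherical diffraction, I: auto-correlation of regular model sets}, Proc. London Math. Soc. 116 (2018), 957--996.

\bibitem{bhc} Armand Borel, Harish-Chandra: \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962), 485--535.

\bibitem{bow} Lewis Bowen: \emph{Free groups in lattices}, Geom. Topol. 13 (2009), 3021--3054.

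\bibitem{hall} Marshall Hall, Jr.: \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. 67 (1949), 421--432.

\bibitem{jeon} BoGwang Jeon: \emph{Realizing algebraic invariants of hyperbolic surfaces}, Trans. Amer. Math. Soc. 371 (2019), 147--172.

\bibitem{km} Jeremy Kahn, Vladimir Markovic: \emph{The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. 182 (2015), 1--72.

\bibitem{mr} Colin Maclachlan, Alan W. Reid: \emph{The arithmetic of hyperbolic 3-manifolds}, Graduate Texts in Mathematics 219, Springer (2003).

\bibitem{neu} Walter D. Neumann: \emph{Realizing arithmetic invariants of hyperbolic 3-manifolds}, Contemp. Math. 541 (2011), 233--246.

\bibitem{osin} Denis V. Osin: \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007), 295--326.

\bibitem{sch} Wolfgang M. Schmidt: \emph{Simultaneous approximation to algebraic numbers by rationals}, Acta Math. 125 (1970), 189--201.

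\bibitem{st} Henry Segerman, Stephan Tillmann: \emph{Pseudo-developing maps for ideal triangulations I: Essential edges and generalised hyperbolic gluing equations}, arXiv:1107.1030.

\bibitem{whi} Hassler Whitney: \emph{Geometric integration theory}, Princeton University Press (1957).

\bibitem{wise} Daniel T. Wise: \emph{The structure of groups with a quasiconvex hierarchy}, Annals of Mathematics Studies 209, Princeton University Press (2021).

\end{thebibliography}
\end{document}
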